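\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Rec}{\mathrm{Rec}}

\title{Tight bounds for $p$-centered colorings\\ in classes of polynomial expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vertex coloring of a graph is \emph{$p$-centered} when each connected subgraph that receives at most $p$ colors has a vertex whose color is unique in that subgraph. Dubois, Joret, Perarnau, Pilipczuk, and Pitois showed that in a class of polynomial expansion such colorings may need $2^{\Omega(\sqrt p)}$ colors, while the known upper bounds are doubly exponential in $p$. We prove that the right answer is $2^{\Theta(p^2/\log^2 p)}$.

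First, we construct a class of linear expansion that requires $2^{\Omega(p^2/\log^2 p)}$ colors. Second, we show that $2^{O(p^2/\log^2 p)}$ colors suffice in every class of polynomial expansion. For the second result we prove that classes of polynomial expansion have polynomial strong coloring numbers, which answers a question of Joret and Wood.
\end{abstract}

\section{Introduction}
Let $G$ be a graph and $p$ a positive integer. A coloring of $V(G)$ is \emph{$p$-centered} when each connected subgraph that receives at most $p$ colors has a vertex whose color is unique in that subgraph.

By a theorem of Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NOM}, the classes of bounded expansion are exactly those in which the number of colors needed is bounded by a function of $p$. This function governs the running time of several algorithms for sparse graphs, and its growth has been studied in many classes. It is polynomial when a minor is excluded~\cite{PS,HLMR}, and even when a topological minor is excluded~\cite{DFMS}. We determine how fast it can grow in a class of polynomial expansion. Throughout, $\log$ is the binary logarithm.

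\paragraph{Superexponential lower bound.}
An \emph{$r$-shallow minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$, called \emph{branch sets}. Let $\nabla_r(G)$ be the largest value of $|E(H)|/|V(H)|$ among the $r$-shallow minors $H$ of $G$, and let $\nabla_r(\mathcal G)$ be its supremum over a class $\mathcal G$. The class has \emph{polynomial expansion} if $\nabla_r(\mathcal G)$ is bounded by a polynomial in $r$. For subgraph-closed classes this is equivalent to having strongly sublinear separators~\cite{DN}.

Dubois, Joret, Perarnau, Pilipczuk, and Pitois~\cite[Theorem 1.1]{DJPPP}, building on~\cite{DFMS,GKRSS}, gave a class with $\nabla_r(\mathcal G)\le r+2$ in which $p$-centered colorings need $2^{\Omega(\sqrt p)}$ colors. In Section~\ref{sec:lower} we obtain a superexponential bound under the same hypothesis.

\begin{theorem}\label{thm:lower}
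There are a class $\mathcal G$ with $\nabla_r(\mathcal G)\le r+2$ for all $r\ge0$ and a constant $c>0$ with the following property. For each $p\ge2$, some $G\in\mathcal G$ has no $p$-centered coloring with fewer than $2^{cp^2/\log^2p}$ colors.
\end{theorem}

\paragraph{Matching upper bound.}
The upper bound noted in~\cite{DJPPP} is $2^{2^{q(p)}}$ for a polynomial $q$. A recent bound of Li and Yang~\cite{LY} is exponential in the weak $2p$-coloring number. That number can itself be exponential in $p$ in a class of polynomial expansion~\cite{DPUY}, so this bound is also doubly exponential here. We know of no better one. In Section~\ref{sec:upper} we show that Theorem~\ref{thm:lower} is optimal up to the constant in the exponent, whatever the degree of the expansion.

\begin{theorem}\label{thm:upper}
For every class $\mathcal G$ of polynomial expansion there is a constant $C$ such that, for each $p\ge2$, every $G\in\mathcal G$ has a $p$-centered coloring with at most $2^{Cp^2/\log^2p}$ colors.
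\end{theorem}

\paragraph{Polynomial strong coloring numbers.}
An \emph{ordered graph} is a graph with a linear order on its vertices. For a vertex $v$ of an ordered graph $G$, let $S_r(v)$ be the set of vertices $u<v$ joined to $v$ by a path of length at most $r$ whose internal vertices are all larger than $v$. Put $s_r(G)=\max_v|S_r(v)|$. The \emph{strong $r$-coloring number} of a graph is the minimum of $1+s_r(G)$ over all orders.

Polynomial strong coloring numbers imply polynomial expansion. Joret and Wood asked whether the converse holds; see~\cite{ER} and~\cite[Question 1]{BCEJM}. The proof of Theorem~\ref{thm:upper} needs a positive answer, with one order serving several radii. (Orders serving all radii, with larger bounds, were studied by van den Heuvel and Kierstead~\cite{HK}.) We give this answer in Section~\ref{sec:scol}.

\begin{theorem}\label{thm:scol}
For every class $\mathcal G$ of polynomial expansion there is an integer $d\ge1$ such that every $G\in\mathcal G$ has an order with $s_r(G)\le(2r)^d$ for all $r\ge1$.
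\end{theorem}

We remark that, by Theorem~\ref{thm:scol} and inequality~\eqref{eq:weak} below, the class of Theorem~\ref{thm:lower} has weak $r$-coloring numbers $2^{O(r)}$. Hence the number of colors in a $p$-centered coloring cannot be bounded by a polynomial in $p$ and the weak coloring number of radius $O(p)$. The second result of~\cite{DJPPP}, on graphs of bounded degree, is not addressed here.

\section{The lower bound}\label{sec:lower}
Call a coloring of an ordered graph \emph{$p$-min-centered} if, in each connected subgraph with at most $p$ colors, the smallest vertex has a unique color. We prove the following ordered version of Theorem~\ref{thm:lower}.

\begin{lemma}\label{lem:ordered}
There is $c>0$ such that for every large $p$ there is an ordered graph $H$ with $s_r(H)\le\max(2,r/4)$ for all $r\ge1$, in which every $p$-min-centered coloring uses at least $2^{cp^2/\log^2p}$ colors.
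\end{lemma}

To derive the theorem we take many copies of each vertex and apply the pigeonhole principle, in the spirit of~\cite{DFMS,DJPPP}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\mathcal G$ consist of all graphs with $\nabla_r(G)\le r+2$ for all $r\ge 0$. It contains $K_2$, so after decreasing $c$ we need only treat large $p$. Take $H$ from Lemma~\ref{lem:ordered}, with vertices $v_1<\dots<v_m$, and let $K$ be the largest integer below $2^{cp^2/\log^2p}$. Let $T$ be the rooted tree with levels $1,\dots,m$ in which each node above the last level has $K^m+1$ children. Define $G$ on $V(T)$ by joining each node of level $i$ to its descendants of level $j$ whenever $i<j$ and $v_iv_j\in E(H)$. Order $G$ by increasing level.

A path in $G$ can leave the subtree of a node $x$ only through a proper ancestor of $x$. So a path witnessing $u\in S_r(x)$ ends at an ancestor of $x$, and its internal vertices are descendants of $x$. Projecting it to $H$ shows that $s_r(G)\le s_r(H)$.

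We next recall why $\nabla_r(G)\le s_{4r+1}(G)$; see~\cite{Zhu}. Order the branch sets of an $r$-shallow minor by their minima. If $I'$ is an earlier neighbor of $I$, then $I\cup I'$ contains a path of length at most $4r+1$ from $\min I$ to $\min I'$. Its first vertex smaller than $\min I$ lies in $I'\cap S_{4r+1}(\min I)$. Thus $I$ has at most $s_{4r+1}(G)$ earlier neighbors. It follows that $G\in\mathcal G$.

Suppose that $G$ has a $p$-centered coloring with $K$ colors. Going up from the leaves, give each node a sequence of colors as follows. A leaf gets its own color. Any other node selects two children with the same sequence, and puts its own color in front of that sequence. Following the selections from the root gives a binary subtree $T'$ in which all nodes of level $i$ have the same color, which we call $f(v_i)$.

Let $H'$ be a connected subgraph of $H$ on which $f$ uses at most $p$ colors, and let $v_i=\min H'$. Take a node $x$ of level $i$ in $T'$, together with its descendants in $T'$ on the levels $j$ with $v_j\in V(H')$. These nodes induce a connected subgraph of $G$ with the same colors as $H'$, and each level in it other than $i$ is represented at least twice. Its unique color must therefore be that of $x$, so $f(v_i)$ is unique in $H'$. Hence $f$ is $p$-min-centered, a contradiction.
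\end{proof}

We turn to the construction for Lemma~\ref{lem:ordered}. A \emph{linked graph} is an ordered graph whose vertices are partitioned into \emph{left} and \emph{right} ones. The edges between the two sides are its \emph{links}. Given integers $n\ge2$ and $h\ge1$, we put $M=2^h$ and define linked graphs $F_0,\dots,F_n$. Each step replaces links by detours through two links, which makes the graph sparser. The detours of different links are merged so that they can be made to share most of their colors.

Let $F_0$ be the complete $2^n$-ary tree of depth $n$, which has $2^{n^2}$ leaves. It is ordered in postorder, so each subtree is an interval ending with its root. The sides are given by the parity of the depth, so all edges are links.

Suppose that $F_j$ is defined, and let $E$ be its set of links. The vertex set of $F_{j+1}$ is the disjoint union of \emph{bags} $B_\alpha$, one for each word $\alpha$ over the alphabet $E$ with $0\le|\alpha|\le M$.
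\begin{enumerate}[(i)]
\item If $|\alpha|<M$, then $B_\alpha$ contains a copy $F^\alpha$ of $F_j-E$. For $e\in E$ we write $a_{\alpha e,0}$ and $b_{\alpha e,0}$ for the vertices of $F^\alpha$ that correspond to the left and the right end of $e$.
\item If $\alpha$ is nonempty, then for each $i\ge1$ such that $2^i$ divides $|\alpha|$, the bag $B_\alpha$ contains two \emph{hubs} $a_{\alpha,i}$ and $b_{\alpha,i}$. Let $\beta$ be the prefix of $\alpha$ of length $|\alpha|-2^{i-1}$. We join $a_{\alpha,i}$ to $a_{\alpha,i-1}$ and $a_{\beta,i-1}$, and we join $b_{\alpha,i}$ to $b_{\alpha,i-1}$ and $b_{\beta,i-1}$.
\item If $|\alpha|=M$, then $B_\alpha$ contains a vertex $z_\alpha$ adjacent to $a_{\alpha,h}$ and $b_{\alpha,h}$.
\end{enumerate}
The bags are ordered by increasing $|\alpha|$, with ties broken arbitrarily. Within a bag the hubs come first, and $F^\alpha$ keeps the order of $F_j$. The right vertices of $F_{j+1}$ are the vertices $z_\alpha$, so its links are the edges from~(iii).

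We need two properties of $F_n$.

\begin{lemma}\label{lem:sparse}
We have $s_r(F_n)\le25r$ for all $r\ge1$.
\end{lemma}

\begin{lemma}\label{lem:labels}
Let the edges of $F_n$ be labeled with at most $\Lambda$ labels, where $M\ge4hn^2\ln\Lambda$. Then there are a vertex $x$ and $2^{n^2}$ vertices $u$, each joined to $x$ by a walk that has minimum $u$ and uses at most $6hn$ labels.
\end{lemma}

Let us first deduce Lemma~\ref{lem:ordered}. Take $h=\lceil4\log p\rceil$ and $n=\lfloor p/(1212h)\rfloor$. Obtain $H$ from $F_n$ by replacing each edge with a path of length $100$, placing the new vertices after all old ones. A new vertex $v$ has $|S_r(v)|\le2$, and an old one has $|S_r(v)|\le25\lfloor r/100\rfloor\le r/4$.

Color $H$ with fewer than $2^{n^2}$ colors, and label each edge of $F_n$ by the set of colors on the $101$ vertices of its path. We may take $\Lambda=2^{101n^2}$, and then $4hn^2\ln\Lambda\le404hn^4\le p^4\le M$. Two of the vertices $u$ given by Lemma~\ref{lem:labels} have the same color. Their walks together give a connected subgraph of $H$ with at most $101\cdot12hn\le p$ colors, whose minimum is one of these two vertices. So the coloring is not $p$-min-centered. As $n=\Theta(p/\log p)$, Lemma~\ref{lem:ordered} follows. It remains to prove the two properties.

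\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
We assign heights to the vertices. In $F_0$ all heights are $0$. In $F_{j+1}$ the copies $F^\alpha$ inherit their heights, the hubs $a_{\alpha,i}$ and $b_{\alpha,i}$ have height $jh+i$, and $z_\alpha$ has height $(j+1)h$. The ends of the links of $F_j$ have height $jh$, so adjacent vertices differ in height by at most~$1$.

For a vertex $v$ of a linked graph, let $R_k(v)$ be the set of vertices $u<v$ joined to $v$ by a path that has at most $k$ links and whose internal vertices are larger than $v$. We claim that for each $v\in V(F_j)$ there are sets $A^1,\dots,A^j$ such that $A^i$ has all its heights in $[(i-1)h,ih]$, with at most four vertices of each height, and
\begin{equation}\label{eq:reach}
|R_k(v)\setminus(A^1\cup\dots\cup A^j)|\le2^{n-j}k\qquad\text{for all }k\ge0.
\end{equation}
The vertices of $S_r(v)$ lie in $R_r(v)$ and have at most $2r+1$ different heights. So the case $j=n$ gives $|S_r(v)|\le r+8(2r+1)\le25r$.

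Let $j=0$, let $u\in R_k(v)$, and let $w$ be the neighbor of $u$ on the path to $v$. Since $u<v\le w$, the vertex $w$ is the parent of $u$ and its subtree contains $v$. This leaves at most $k$ choices for $w$ and $2^nk$ choices for $u$.

Now consider $F_{j+1}$. Let $B^*_\alpha$ be the union of the bags whose words have $\alpha$ as a prefix. Let $A_\alpha$ consist of the vertices $a_{\beta,i}$ and $b_{\beta,i}$, with $i\ge0$, such that $\beta$ is a nonempty prefix of $\alpha$, its length is divisible by $2^i$, and $|\beta|\ge|\alpha|-2^i$. This set has at most four vertices for each $i$, and it contains the hubs of $B_\alpha$. By~(ii), each vertex outside $B^*_\alpha$ with a neighbor in $B^*_\alpha$ belongs to $A_\alpha$ and lies in the bag of a proper prefix of $\alpha$.

Let $v\in B_\alpha$ and put $A^{j+1}=A_\alpha$. A path witnessing $u\in R_k(v)$ stays in $B^*_\alpha$, except possibly for $u$. Hence either $u\in A_\alpha$, or both $u$ and $v$ lie in $F^\alpha$. If $v$ is not in $F^\alpha$, we are done by taking $A^1,\dots,A^j$ empty.

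Suppose that $u,v\in V(F^\alpha)$. Each excursion of the path out of $F^\alpha$ runs in a single set $B^*_{\alpha e}$, and so it joins the two ends of $e$. It visits some $z_\gamma$, because these vertices separate the $a$-hubs and the copies of left vertices from the $b$-hubs and the copies of right vertices. Thus it uses at least two links. Replacing each excursion by its link $e$ shows that $u\in R_{\lfloor k/2\rfloor}(v)$ in $F_j$. So~\eqref{eq:reach} follows by induction, with $A^1,\dots,A^j$ taken in the copy $F^\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:labels}]
An \emph{embedding} of $F_j$ is an order-preserving injection $V(F_j)\to V(F_n)$ that maps all edges other than links to edges. A \emph{route} for a link is a walk in $F_n$ between the images of its ends whose minimum is one of these images. We show, for $j=n,n-1,\dots,0$, that $F_j$ has an embedding with the following property.
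\begin{quote}
$(*)$ For $1\le m\le n$, any $m$ links have routes that together use at most $4h(n-j)+2hm$ labels.
\end{quote}
For $j=0$ this proves the lemma: take for $x$ the image of the root, and for each leaf concatenate routes for the $n$ links on its path from the root. For $j=n$ the identity satisfies $(*)$.

Suppose that $F_{j+1}$ is embedded, and identify its vertices with their images. For each word $\gamma$ of length $M$, apply $(*)$ to the two links at $z_\gamma$. This gives a walk $Q_\gamma$ from $a_{\gamma,h}$ to $b_{\gamma,h}$ whose minimum lies in $B_\gamma$ and whose label set $C_\gamma$ has size at most $4h(n-j)$. For a word $\alpha$, let
\[
\mathcal C_\alpha=\{C_\gamma:\ |\gamma|=M\text{ and }\alpha\text{ is a prefix of }\gamma\}.
\]
Then $1\le|\mathcal C_\alpha|\le\Lambda^{4hn}$ and $\mathcal C_{\alpha e}\subseteq\mathcal C_\alpha$. Some $\alpha$ with $|\alpha|<M$ satisfies
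\[
|\mathcal C_{\alpha e}|>(1-1/n)\,|\mathcal C_\alpha|\qquad\text{for every link $e$ of $F_j$}.
\]
Indeed, otherwise we could build, letter by letter, a word $\gamma$ of length $M$ with $|\mathcal C_\gamma|\le(1-1/n)^M\Lambda^{4hn}<1$. We embed $F_j$ as the copy $F^\alpha$.

Take any $m\le n$ links of $F_j$. By the choice of $\alpha$, their families $\mathcal C_{\alpha e}$ have a common member $C$. For each of these links $e$, choose $\gamma$ extending $\alpha e$ with $C_\gamma=C$. Let $\gamma_i$ be the shortest prefix of $\gamma$ that extends $\alpha e$ and has length divisible by $2^i$. Then $a_{\gamma_0,0},a_{\gamma_1,1},\dots,a_{\gamma_h,h}$ is a path without links from $a_{\alpha e,0}$ to $a_{\gamma,h}$. Follow this path, then $Q_\gamma$, and then the analogous path from $b_{\gamma,h}$ to $b_{\alpha e,0}$. All internal vertices of the resulting walk come after $F^\alpha$, so it is a route for $e$. It uses at most $2h$ labels outside $C$, which proves $(*)$ for $j$.
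\end{proof}

\section{Strong coloring numbers}\label{sec:scol}
In this section we prove Theorem~\ref{thm:scol}. Fix a class $\mathcal G$ of polynomial expansion, which we may assume is closed under subgraphs. All constants and polynomials depend only on $\mathcal G$.

For a vertex $v$ and a set $Z$ in a graph $G$, let $N_r(v,Z)$ be the set of vertices $u\ne v$ joined to $v$ by a path of length at most $r$ with no internal vertex in $Z$. Note that $u$ may belong to $Z$. We call $Z$ an \emph{$(r,T)$-shield} for a set $X$ if $|N_r(v,Z)\cap X|\le T$ for every $v\notin Z$.

\begin{lemma}\label{lem:shield}
There is an integer $b\ge1$ such that for all $G\in\mathcal G$ and all integers $r\ge1$ and $k\ge2$, every $X\subseteq V(G)$ has an $(r,(rk)^b)$-shield of size at most $|X|/k$.
\end{lemma}

To derive the theorem we want a decreasing chain of sets, each containing shields of all radii for the previous one. The difficulty is that a shield for $X$ need not lie in $X$, and adding it to $X$ calls for a new shield. We therefore grow all the sets together, by a weight-raising procedure of the kind used for covering problems~\cite{BE}.

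\begin{proof}[Proof of Theorem~\ref{thm:scol}]
Let $G\in\mathcal G$ have $n$ vertices, and put $k_r=32r^3$ and $T_r=(rk_r)^b$. For each $j\ge0$ and $1\le r\le n$ we maintain a function $w_{j,r}$ on $V(G)$, initially zero. These functions define the sets
\[
Z_{j,r}=\{u:w_{j,r}(u)\ge1\},\qquad X_0=V(G),\qquad X_{j+1}=\bigcup_{i\ge j}\ \bigcup_{r=1}^nZ_{i,r}.
\]
As long as some $Z_{j,r}$ is not an $(r,2T_r)$-shield for $X_j$, we perform the following \emph{$(j,r)$-step}. Choose $v\notin Z_{j,r}$ and $2T_r$ paths of length at most $r$ from $v$ to distinct vertices of $X_j\setminus\{v\}$, with no internal vertex in $Z_{j,r}$. For each of these paths, increase $w_{j,r}$ by $1/(2T_r)$ on all its vertices but the last.

A step changes only values below $1$, and raises each by at most $1$. So all values stay below $2$. Also, the sets $Z_{j,r}$ and $X_j$ never shrink.

Consider any moment of the process, and let $m$ be the number of $(j,r)$-steps made so far. By Lemma~\ref{lem:shield}, the current set $X_j$ has an $(r,T_r)$-shield $Z^*$ with $|Z^*|\le|X_j|/k_r$. The paths of each past $(j,r)$-step end in the current $X_j$, so at least $T_r$ of them meet $Z^*$ before their last vertex. Each such step thus raised the sum of $w_{j,r}$ over $Z^*$ by at least $1/2$, and hence $m\le4|Z^*|$. Each step raised the sum over $V(G)$ by at most $r$. Therefore
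\[
|Z_{j,r}|\le rm\le\frac{4r|X_j|}{k_r}=\frac{|X_j|}{8r^2}.
\]
Summing over $r$ gives $|X_{j+1}|\le|X_j|/4+|X_{j+2}|$. Only finitely many steps have been made, so $X_j$ is empty for large $j$. Downward induction now gives $|X_{j+1}|\le|X_j|/2$ for all $j$. In particular, $X_j$ is always empty for $j>\log n$. As $m\le4n$ for each of the remaining pairs $(j,r)$, the process stops.

Order $G$ so that, for each $j$, the final set $X_j$ precedes its complement. Let $v\in X_j\setminus X_{j+1}$ and $r\le n$. The vertices smaller than $v$ lie in $X_j$, while $v$ and the larger vertices lie outside $X_{j+1}\supseteq Z_{j,r}$. Hence $S_r(v)\subseteq N_r(v,Z_{j,r})\cap X_j$, and $|S_r(v)|\le2T_r\le(2r)^{5b+1}$. For $r>n$ we have $S_r(v)=S_n(v)$.
\end{proof}

It remains to prove Lemma~\ref{lem:shield}. We use the following separator theorem.

\begin{theorem}[{\cite[Corollary 2]{DN}}]\label{thm:sep}
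There is $\varepsilon>0$ such that every $n$-vertex graph in $\mathcal G$ has a set of $O(n^{1-\varepsilon})$ vertices whose removal leaves components with at most $2n/3$ vertices.
\end{theorem}

As in~\cite{LT}, apply this repeatedly to the components with more than $\kappa$ vertices, charging each separator evenly to the vertices of its component. The charges of a vertex are bounded by a geometric series with sum $O(\kappa^{-\varepsilon})$. So, for every $q\ge1$, deleting at most a $1/q$ fraction of the vertices of a graph in $\mathcal G$ leaves components of size polynomial in $q$.

\begin{proof}[Proof of Lemma~\ref{lem:shield}]
Let $m=\lceil2\nabla_r(\mathcal G)\rceil+1$. We begin with the closure construction of Drange et al.~\cite{Drange}. Start with $Y=X$, partitioned into singletons. While there is $v\notin Y$ such that $N_r(v,Y)$ meets $m$ different parts, take $m$ witnessing paths, and add their vertices outside $Y$ to $Y$ as one new part. This part has at most $rm$ vertices and radius at most $r$, and it is adjacent to $m$ older parts. After $i$ rounds, contracting the parts gives $mi\le(m/2)(|X|+i)$, so $i\le|X|$. At the end, $|Y|\le(1+rm)|X|$.

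Put $\pi(v)=N_r(v,Y)\cap Y$ for $v\notin Y$, and $\pi(v)=\{v\}$ for $v\in Y$. Then $|\pi(v)|\le\mu:=rm^2$ for all $v$.

Let $\Gamma$ be the graph on $Y$ in which two vertices are adjacent if $G$ has a path of length at most $r$ between them with no internal vertex in $Y$. Fix such a path $P_e$ for each $e\in E(\Gamma)$. If $v$ is internal to $P_e$, then both ends of $e$ lie in $\pi(v)$. So $v$ is internal to at most $\mu^2$ of the paths, and we can greedily choose at least $|E(\Gamma)|/(r\mu^2)$ of them that are internally disjoint. These form an $r$-shallow minor on $Y$, whence $|E(\Gamma)|\le r\mu^2m|Y|$.

Let $H$ be the subgraph of $G$ formed by $Y$ and all paths $P_e$. By the above, there is an integer $\lambda\ge1$, polynomial in $r$, such that $|V(H)|\le\lambda|X|$ and $2|E(\Gamma)|\le\lambda|X|$. Choose $Z_0\subseteq V(H)$ of size at most $|V(H)|/(2k\lambda\mu)$ such that the components of $H-Z_0$ have at most $\kappa$ vertices, with $\kappa$ polynomial in $r$ and $k$. Define
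\[
Z=\bigcup_{z\in Z_0}\pi(z)\ \cup\ \{y\in Y:\deg_\Gamma(y)\ge2k\lambda\}.
\]
Each of the two parts has size at most $|X|/(2k)$. If $e$ is an edge of $\Gamma-Z$, then $P_e$ avoids $Z_0$. Hence each component of $\Gamma-Z$ has at most $\kappa$ vertices, and its closed neighborhood in $\Gamma$ has at most $2k\lambda\kappa$ vertices.

Finally, let $v\notin Z$ and $u\in N_r(v,Z)\cap X$. The vertices of $Y$ on a witnessing path form a path in $\Gamma$ from some $y\in\pi(v)$ to $u$, and only its last vertex can be in $Z$. If $y\in Z$, then $u=y$. Otherwise $u$ lies in the closed neighborhood of the component of $\Gamma-Z$ containing $y$. So there are at most $2k\lambda\kappa\mu$ choices for $u$, which is at most $(rk)^b$ for a suitable $b$.
\end{proof}

\section{The upper bound}\label{sec:upper}
In this section we prove Theorem~\ref{thm:upper}. Fix $G\in\mathcal G$, ordered as in Theorem~\ref{thm:scol}. Implicit constants depend only on $d$. A $p$-centered coloring is also $p'$-centered for $p'\le p$, so we may assume that $p$ is large in terms of $d$.

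Given a coloring $\psi$, call a path \emph{light} if $\psi$ uses at most $p$ colors on it. Let $U(v)$ be the set of vertices $u$ joined to $v$ by a light path with minimum $u$.

\begin{lemma}\label{lem:main}
There is a coloring $\psi$ of $G$ with $2^{O(p^{3/2}\log p)}$ colors such that $|U(v)|\le2^{O(p^2/\log^2p)}$ for every $v$.
\end{lemma}

To deduce the theorem, color the vertices greedily in increasing order so that $f(v)\ne f(u)$ for all $u\in U(v)\setminus\{v\}$. The product coloring $(\psi,f)$ has $2^{O(p^2/\log^2p)}$ colors. If it uses at most $p$ of them on a connected subgraph $H$, then $\min H\in U(v)$ for all $v\in V(H)$, so the color of $\min H$ is unique in $H$. The rest of the section proves Lemma~\ref{lem:main}.

For $y\ge u$, let $\delta_u(y)$ be the distance from $u$ to $y$ in the subgraph induced by the vertices that are at least $u$. Let $W_r(y)=\{u\le y:\delta_u(y)\le r\}$; these are the vertices \emph{weakly $r$-reachable} from $y$. A \emph{record} of a walk is a vertex smaller than all vertices before it on the walk. In particular, the first vertex is a record.

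If two consecutive records $u$ and $u'$ are $i$ steps apart, then $u'\in S_i(u)$, and this set has size at most $(2i)^d\le2^{di}$. There are $2^r$ sequences of positive integers with sum at most $r$. This gives the known estimate (compare~\cite{DPUY})
\begin{equation}\label{eq:weak}
|W_r(y)|\le2^{(d+1)r}.
\end{equation}
Put $\rho=\lfloor\log p/(2d+2)\rfloor$, so that $|W_\rho(y)|\le\sqrt p$ and $|W_{2\rho}(y)|\le p$.

Let $r_0=2^{2p+2}$, and let $D$ be the acyclic digraph with an arc from each vertex $v$ to every vertex of $S_{r_0}(v)$. Its out-degrees are at most $t=(2r_0)^d=2^{O(p)}$.

\begin{lemma}\label{lem:records}
Take any family of walks in $G$ that start at the same vertex $x$ and have length at most $r_0/2$. Their records, listed in decreasing order, form a directed path in $D$.
\end{lemma}
\begin{proof}
Let $u>u'$ be consecutive in the list. Go from $u$ back to $x$ along a walk that has $u$ as a record, and then from $x$ to $u'$ along a walk that has $u'$ as a record. The record preceding $u'$ on the second walk is at least $u$. Hence all vertices visited before $u'$ are at least $u$, and $u'\in S_{r_0}(u)$.
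\end{proof}

We first color $D$ so that short directed paths have few repeated colors.

\begin{lemma}\label{lem:hash}
There is a coloring $\varphi$ with $2^{O(p\log p)}$ colors such that every directed path of $D$ with $n\le4p\rho$ vertices receives at least $n-n/(8\rho)$ colors.
\end{lemma}
\begin{proof}
Put $\ell=4p\rho$ and $\lambda=(4t)^{8\rho}$. We use $\ell\lambda$ colors. Give a directed path with $n$ vertices and $n-i$ colors the weight $(4t)^{-n}\lambda^i$. Let $\Phi(v)$ be the total weight of the directed paths that start at $v$ and have at most $\ell$ vertices. We color the vertices in increasing order, keeping $\Phi\le1$ on the colored ones.

Give the next vertex $v$ a uniformly random color. A path $Q$ starting at an out-neighbor of $v$, with fewer than $\ell$ vertices, contains this color with probability at most $1/\lambda$. So the expected weight of $vQ$ is at most $2/(4t)$ times the weight of $Q$. Hence the expectation of $\Phi(v)$ is at most $1/(4t)+t\cdot2/(4t)<1$, and some color for $v$ works. In the end every path with at most $\ell$ vertices has weight at most $1$, which means $8\rho i\le n$.
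\end{proof}

By Lemma~\ref{lem:records}, any two vertices of $W_\rho(y)$ lie on a directed path with at most $2\rho+1<8\rho$ vertices. Thus $\varphi$ is injective on $W_\rho(y)$.

Define $\psi(y)$ to be the list of the pairs $(\varphi(u),\delta_u(y))$ for $u\in W_\rho(y)$, in increasing order of $u$. Lists of this form, with radius $p$ and a different base coloring, are used by Li and Yang~\cite{LY}. Our lists have at most $\sqrt p$ entries, so $\psi$ has $2^{O(p^{3/2}\log p)}$ colors. The last entry of $\psi(y)$ determines $\varphi(y)$.

For a path $P$ in $G$ and $x\in V(P)$, let $\Rec(P,x)$ be the set of records of the two subpaths that lead from $x$ to the ends of $P$.

\begin{lemma}\label{lem:short}
A light path $P$ has fewer than $2^{2p}$ vertices, and $|\Rec(P,x)|\le2p$ for all $x\in V(P)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hash}, no directed path of $D$ with $2p+1$ vertices lies in $V(P)$. By Lemma~\ref{lem:records}, the second assertion therefore holds for light paths with at most $2^{2p}$ vertices. On the other hand, every path $Q$ with at least $2^j$ vertices has a vertex $x$ with $|\Rec(Q,x)|\ge j+1$: delete its minimum and apply induction to the longer remaining part. So $P$ has no subpath with $2^{2p}$ vertices.
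\end{proof}

Call a vertex $u$ \emph{deep} in a path $P$ if $P$ has a subpath with minimum $u$ that contains a vertex $y$ with $\delta_u(y)\ge\rho$. The next lemma says that deep records which are far apart cost $\Omega(\rho)$ colors each. We apply it twice, and each application saves a factor $\log p$ in the exponent.

\begin{lemma}\label{lem:deep}
Let $P$ be a light path and $x\in V(P)$. Let $I\subseteq\Rec(P,x)$ be a set of vertices deep in $P$ such that $u\notin W_{2\rho}(u')$ for all distinct $u,u'\in I$. Then $|I|\le3p/\rho$.
\end{lemma}
\begin{proof}
Let $u\in I$. Since $u$ is deep, there is a set $Y_u$ of $\rho$ vertices of $P$ on which $\delta_u$ takes the values $1,\dots,\rho$. For $y\in Y_u$, the only entry of $\psi(y)$ with first coordinate $\varphi(u)$ is $(\varphi(u),\delta_u(y))$. Hence $|\psi(Y_u)|=\rho$.

Take a maximal collection of disjoint pairs $\{u,u'\}\subseteq I$ with $\psi(Y_u)\cap\psi(Y_{u'})\ne\emptyset$, and let $\mu$ be the number of pairs. The sets $\psi(Y_u)$ of the unpaired vertices are disjoint, so $|I|-2\mu\le p/\rho$. It suffices to show $\mu\le p/\rho$.

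Consider one pair, with $y\in Y_u$, $y'\in Y_{u'}$ and $\psi(y)=\psi(y')$. Say that $u$ is the $i$th smallest vertex of $W_\rho(y)$ and $u'$ is the $i'$th smallest vertex of $W_\rho(y')$. By symmetry assume $i\le i'$. The $i$th smallest vertex $z$ of $W_\rho(y')$ satisfies $\varphi(z)=\varphi(u)$ and $z\le u'$. There is a walk from $u'$ through $y'$ to $z$ that has length at most $2\rho$ and minimum $z$. So $z\in W_{2\rho}(u')$, and in particular $z\ne u$. Append this walk to the subpath of $P$ from $x$ to $u'$. The result has $z$ as a record, has at most $2\rho$ records outside $\Rec(P,x)$, and has length at most $r_0/2$ by Lemma~\ref{lem:short}.

Apply Lemma~\ref{lem:records} to these $\mu$ walks and the two subpaths from $x$ to the ends of $P$. We obtain a directed path $Q$ that contains $I$ and all the vertices $z$. By Lemma~\ref{lem:short} we have $\mu\le p$, and $Q$ has $n\le2p+2\rho\mu\le4p\rho$ vertices. One vertex of each pair shares its $\varphi$-color with another vertex of $Q$, so $Q$ has at most $n-\mu/2$ colors. Lemma~\ref{lem:hash} gives
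\[
\frac\mu2\le\frac n{8\rho}\le\frac p{4\rho}+\frac\mu4,
\]
that is, $\mu\le p/\rho$.
\end{proof}

The first application bounds how far a light path can travel. Put $m=\lfloor3p/\rho\rfloor+1$ and $L=\rho\,8^m=2^{O(p/\log p)}$.

\begin{lemma}\label{lem:distance}
If $P$ is a light path with minimum $u$, then $\delta_u(y)<L$ for all $y\in V(P)$.
\end{lemma}
\begin{proof}
Suppose not. The function $\delta=\delta_u$ changes by at most $1$ along each edge of $P$. So it maps each subpath onto an interval of integers, and each subinterval of that interval is the image of a further subpath.

We choose subpaths $P_1\supseteq\dots\supseteq P_m$ of $P$ such that the interval $\delta(P_i)$ has length $L_i=\rho\,8^{m+1-i}$, and we write $u_i=\min P_i$. The path $P_1$ exists because $L_1=L$. Given $P_i$, one of the two subintervals of length $L_{i+1}$ at the ends of $\delta(P_i)$ is at distance at least $3L_{i+1}>2\rho$ from $\delta(u_i)$. Choose $P_{i+1}$ with this image.

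All $u_i$ belong to $\Rec(P,u_m)$. Since $u_i\ge u$, we have $\delta_{u_i}(y)\ge|\delta(y)-\delta(u_i)|$ for every vertex $y\ge u_i$ of $P$. Some $y\in V(P_i)$ has $|\delta(y)-\delta(u_i)|\ge L_i/2\ge\rho$, so $u_i$ is deep. For $i\ne j$ we have $|\delta(u_i)-\delta(u_j)|>2\rho$, so $u_i\ne u_j$ and $u_i\notin W_{2\rho}(u_j)$. As $m>3p/\rho$, this contradicts Lemma~\ref{lem:deep}.
\end{proof}

The second application bounds how often a light path can travel far.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $u\in U(v)$, and let $P$ be a light path from $v$ to $u$ with records $v=v_1>\dots>v_n=u$. By Lemma~\ref{lem:short}, $n\le2p$. We go from $v$ to $u$ by a sequence of moves. Suppose we are at $v_i$ with $i<n$. If some $v_j$ with $j>i$ belongs to $W_{2\rho}(v_i)$, we make a \emph{short move} to $v_j$. Otherwise we make a \emph{long move} to $v_{i+1}$.

Consider a long move from $v_i$, and let $y$ be the vertex just before $v_{i+1}$ on $P$. The subpath from $v_i$ to $y$ is light and has minimum $v_i$. Lemma~\ref{lem:distance} gives $\delta_{v_i}(y)<L$, so $v_{i+1}\in S_L(v_i)$. Since $v_{i+1}\notin W_{2\rho}(v_i)$, we also have $\delta_{v_i}(y)\ge2\rho$, so $v_i$ is deep. By the rule for choosing moves, Lemma~\ref{lem:deep} applies to the set of vertices at which long moves start. Hence there are at most $3p/\rho$ long moves.

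There are fewer than $2^{2p}$ patterns of short and long moves. From a given vertex, a short move has at most $p$ possible targets and a long move has at most $(2L)^d$. Therefore
\[
|U(v)|\le2^{2p}\cdot p^{2p}\cdot(2L)^{3dp/\rho}=2^{O(p^2/\log^2p)}.
\]
This proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:upper}.
\end{proof}

\end{document}
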